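\documentclass[11pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathrsfs}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{remark}[theorem]{\bf Remark}

\numberwithin{equation}{section}

\begin{document}
%------------------------------------------------------------------------------
\begin{center}
{\Large\bf
A quadratic upper bound for Rayleigh--Taylor bubbles \\[0.5ex] at Atwood number one}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Rayleigh--Taylor instability of an ideal fluid in irrotational motion above a vacuum.
This is the case of Atwood number one, at which the known bounds for the constant in the growth law
$h=\alpha gt^2$ diverge.
We prove, in any dimension, that the bubbles of every classical solution stay below the height
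$\frac58g(t+t_0)^2$, where $t_0$ depends only on the oscillations of the initial surface and of the
initial velocity potential, and not on their wavelength or regularity.
For periodic flows we also bound the energy per unit area by $\frac{5}{216}g^3t^4$ to leading order,
uniformly in the period.
The powers of $t$ are optimal up to logarithmic factors.
\end{abstract}

%------------------------------------------------------------------------------
\section{Introduction}
\label{section:intro}
We study the irrotational motion of an inviscid and incompressible fluid of unit density which is placed
above a vacuum, or above a gas of negligible density at constant pressure.
Points of $\mathbf{R}^{n+1}$, $n\geq1$, are written as $X=(\boldsymbol{x},z)$ with the $z$-axis directed
upward, and $\nabla$ and $\Delta$ act on all the components of $X$.
At time $t$ the fluid fills a region $\Omega(t)$, bounded from below by a free surface $\Gamma(t)$ which
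need not be a graph.
The velocity is the gradient of a bounded potential $\Phi(X,t)$ such that
\begin{equation}\label{intro:eq}
\begin{cases}
 \Delta\Phi=0 & \mbox{in}\quad \Omega(t), \\
 \partial_t\Phi+\frac12|\nabla\Phi|^2+gz=0 & \mbox{on}\quad \Gamma(t),
\end{cases}
\end{equation}
where $g>0$ is the acceleration of gravity, and $\Gamma(t)$ is carried by the flow.
Surface tension is neglected.

Since the works of Lord Rayleigh~\cite{Rayleigh1883} and G. I. Taylor~\cite{Taylor1950} it has been known that
a small perturbation of the flat surface with wave number $k$ grows at the rate $\sqrt{gk}$.
The initial value problem is ill-posed in Sobolev spaces, while it is locally solvable for analytic data;
see D. G. Ebin~\cite{Ebin1988} and C. Sulem and P.-L. Sulem~\cite{SulemSulem1985}.
In the nonlinear stage, spikes of fluid fall down and bubbles rise between them.
We are interested in the height of the bubbles
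\[
h(t)=\sup\{z \,;\, (\boldsymbol{x},z)\in\Gamma(t)\}.
\]
As the growth rate is unbounded in $k$, the linear theory gives no bound for $h(t)$ in terms of the initial
amplitude, however short the time is.

For two fluids of densities $\rho_+>\rho_-$ and a perturbation containing many wavelengths, the
central law of the subject is
\begin{equation}\label{intro:law}
h(t)\approx\alpha Agt^2, \qquad A=\frac{\rho_+-\rho_-}{\rho_++\rho_-}.
\end{equation}
Here $A$ is the Atwood number, and \eqref{intro:eq} corresponds to $A=1$.
The law was observed in the experiments of K. I. Read~\cite{Read1984} and in the computations of
D. L. Youngs~\cite{Youngs1984}.
It is explained by models of competing bubbles, such as those of
D. H. Sharp and J. A. Wheeler~\cite{SharpWheeler1961} and U. Alon, J. Hecht, D. Ofer, and
D. Shvarts~\cite{Alon1995}.
G. Dimonte and M. Schneider~\cite{DimonteSchneider2000} found experimentally that $\alpha$ remains close to
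$0.05$ when $A$ approaches one.

The rigorous results on \eqref{intro:law} behave quite differently in this limit.
K. Kalinin, G. Menon, and B. Wu~\cite{KalininMenonWu} considered horizontally periodic flows of two miscible
inviscid fluids.
For the released potential energy per unit area $E_p$, normalized by $\rho_+-\rho_-$, they proved that
\begin{equation}\label{intro:KMW}
\limsup_{t\to\infty}\frac{E_p(t)}{g^3t^4}\leq\frac{A^2}{24(1-A^2)}
\end{equation}
independently of the period, and they interpreted this as $\alpha\leq1/(1-A)$ in an averaged sense.
B. Gebhard, J. J. Kolumb\'an, and L. Sz\'ekelyhidi, Jr.~\cite{GKS2021} constructed, for large density ratios,
admissible weak solutions of the two-fluid Euler equations whose mixing zone extends up to the height
$\frac12(\sqrt{\rho_+/\rho_-}-1)gt^2$.
All these constants diverge as $A\to1$.
For the problem \eqref{intro:eq} itself, T. Alazard and C. Zuily~\cite{AlazardZuily} derived from a virial
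identity lower bounds for the growth of the surface.
To our knowledge, no upper bound of the form \eqref{intro:law} has been proved at $A=1$.

In fact, such a bound cannot follow from the conservation laws of mass, momentum, and energy alone.
Suppose that the fluid is initially at rest in $\{z>0\}$, and let the slab $\{0<z<\ell\}$ fall freely while the
rest of the fluid stays where it is.
This motion satisfies all these laws in the sense of distributions, but $h(t)=\ell$ for every $t>0$, and
$\ell$ is arbitrary.

The aim of this paper is to prove the upper bound in \eqref{intro:law} at $A=1$.
We show that if the initial surface lies in $\{0\leq z\leq a\}$ and the oscillation of the initial potential
is $\kappa$, then every classical solution satisfies
\begin{equation}\label{intro:main}
h(t)\leq\frac58\,g(t+t_0)^2, \qquad
t_0=\max\biggl\{\Bigl(\frac{2a}{g}\Bigr)^{1/2},\Bigl(\frac{20\kappa}{g^2}\Bigr)^{1/3}\biggr\}
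\end{equation}
(Theorem~\ref{B:main}).
The estimate is pointwise, it holds in any dimension and also in containers, and it involves neither a
horizontal length nor any derivative of the data.
The proof uses the fact, violated by the falling slab, that each point of $\Gamma(t)$ comes from $\Gamma(0)$.
The trace of $\Phi$ on the surface is then the action of a surface particle.
A lower bound for this action turns Bernoulli's equation into a linear inequality between the two harmonic
functions $\Phi$ and $\partial_t\Phi$, which extends to the whole fluid.

We also obtain a finite counterpart of \eqref{intro:KMW} at $A=1$ (Theorem~\ref{E:main}) and a bound for
time-dependent forces, which covers the Richtmyer--Meshkov problem and water waves (Theorem~\ref{F:main}).
Finally, we construct solutions which attain the order $gt^2$ up to a logarithmic factor
(Theorem~\ref{O:main}).
Our upper bounds are a priori estimates, valid as long as a classical solution exists.
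We do not prove long-time existence for general data, and we do not determine the best constant
in \eqref{intro:main}.

%------------------------------------------------------------------------------
\section{Preliminaries}
\label{section:pre}
It costs nothing to allow rigid walls and other forces than a uniform gravity.
Let $D$ be a domain in $\mathbf{R}^{n+1}$, the container, whose boundary $\Sigma$ is empty or of class $C^2$
with unit normal $\nu$.
We regard $\Omega(t)$ as a relatively open subset of $\overline{D}$, so that it includes the wetted part of
the wall.
The free surface $\Gamma(t)$ is the boundary of $\Omega(t)$ relative to $\overline{D}$ and is supposed to be
nonempty.
Given a continuous force potential $U(X,t)$, we consider the equations
\begin{equation}\label{pre:eq}
\begin{cases}
 \Delta\Phi=0 & \mbox{in}\quad \Omega(t)\cap D, \\
 \partial_\nu\Phi=0 & \mbox{on}\quad \Omega(t)\cap\Sigma, \\
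 \partial_t\Phi+\frac12|\nabla\Phi|^2+U=0 & \mbox{on}\quad \Gamma(t).
\end{cases}
\end{equation}
We say that $(\Omega,\Phi)$ is a classical solution on $[0,T]$ if the following conditions hold.
\begin{itemize}
\item[(C1)]
The set $\mathcal{O}=\{(X,t) \,;\, X\in\Omega(t),\ 0\leq t\leq T\}$ is relatively open in
$\overline{D}\times[0,T]$, and its relative boundary is $\{(X,t) \,;\, X\in\Gamma(t),\ 0\leq t\leq T\}$.
\item[(C2)]
$\Phi$ is the restriction to $\overline{\mathcal{O}}$ of a $C^1$ function, is of class $C^2$ in $\mathcal{O}$,
and satisfies \eqref{pre:eq}.
The functions $\Phi$, $\nabla\Phi$, and $\partial_t\Phi$ are bounded in $\mathcal{O}$.
\item[(C3)]
For each $t\in[0,T]$ and $X\in\Gamma(t)$ there is a $C^1$ curve $Y$ such that $Y(t)=X$, and
$Y(s)\in\Gamma(s)$ and $\dot{Y}(s)=\nabla\Phi(Y(s),s)$ for $0\leq s\leq t$.
\end{itemize}
Condition (C3) is the kinematic condition, and we call $Y$ a surface trajectory.
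For a smooth flow it is equivalent to the equality of the normal velocities of the surface and of the fluid.
The sizes of the bounds in (C2) will not appear in any of our theorems.
Throughout the paper we assume that we are in one of the following two cases.
\begin{itemize}
\item[(H1)]
Each $\Omega(t)$ is bounded, or else $D$ and the solution are periodic in $\boldsymbol{x}$ and $z$ is bounded
on each $\Omega(t)$.
\item[(H2)]
$D=\mathbf{R}^{n+1}$ and each $\Omega(t)$ is contained in a half-space.
\end{itemize}

\begin{lemma}\label{pre:max}
Let $t\in[0,T]$, $\lambda,\mu\in\mathbf{R}$, and $u=\lambda\partial_t\Phi(\cdot,t)+\mu\Phi(\cdot,t)$.
Then $u\leq\sup_{\Gamma(t)}u$ in $\overline{\Omega(t)}$.
\end{lemma}

\begin{proof}[{\bf Proof}.]
By (C1) and (C2), $\partial_t\Phi(\cdot,t)$ is a locally uniform limit of harmonic difference quotients, and
the boundary condition on the fixed wall can be differentiated in $t$.
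Hence $u$ is bounded and continuous in $\overline{\Omega(t)}$, harmonic in $\Omega(t)\cap D$, and of class
$C^1$ up to $\Omega(t)\cap\Sigma$, where $\partial_\nu u=0$.
Put $m=\sup_{\Gamma(t)}u$.

In the case (H1), $u$ attains its maximum.
If this maximum is larger than $m$, the set where it is attained is closed and contained in $\Omega(t)$.
By the strong maximum principle and Hopf's lemma, this set is also relatively open in $\overline{D}$.
It is then equal to $\overline{D}$, which is impossible since $\Gamma(t)\neq\emptyset$.

In the case (H2), the function $\max\{u-m,0\}$, extended by zero outside $\Omega(t)$, is bounded, continuous,
and subharmonic in $\mathbf{R}^{n+1}$, and it vanishes outside a half-space.
It vanishes identically by the Phragm\'en--Lindel\"of principle for that half-space.
\end{proof}

Adding a constant to $\Phi$, we normalize it and define $\kappa$ by
\begin{equation}\label{pre:kappa}
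\inf_{\Gamma(0)}\Phi(\cdot,0)=0, \qquad \kappa=\sup_{\Gamma(0)}\Phi(\cdot,0).
\end{equation}
By Lemma~\ref{pre:max} we have $0\leq\Phi(\cdot,0)\leq\kappa$ in $\Omega(0)$.
In particular, $\kappa=0$ if and only if the fluid starts from rest.

We will evaluate $\Phi$ in two ways at a point which the surface reaches for the first time: by waiting
at this point, and by following the particle which arrives there.
The next two lemmas correspond to these two ways.

\begin{lemma}\label{pre:hit}
If $X\in\Omega(0)$ and $X\notin\Omega(t)$, then there is $t_1\in(0,t]$ such that $X\in\Omega(s)$ for
$0\leq s<t_1$ and $X\in\Gamma(t_1)$.
\end{lemma}

\begin{proof}[{\bf Proof}.]
Let $t_1=\inf\{s \,;\, X\notin\Omega(s)\}$.
Since $\mathcal{O}$ is relatively open, we have $t_1>0$ and
$(X,t_1)\in\overline{\mathcal{O}}\setminus\mathcal{O}$.
Hence $X\in\Gamma(t_1)$ by (C1).
\end{proof}

\begin{lemma}\label{pre:action}
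Along any surface trajectory we have
\[
\Phi(Y(t),t)\geq\int_0^t\Bigl(\frac12|\dot{Y}(s)|^2-U(Y(s),s)\Bigr){\rm d}s.
\]
\end{lemma}

\begin{proof}[{\bf Proof}.]
By (C3) and the last equation in \eqref{pre:eq},
\[
\frac{\rm d}{{\rm d}s}\Phi(Y(s),s)=\partial_t\Phi+|\nabla\Phi|^2=\frac12|\dot{Y}|^2-U.
\]
This is the classical Lagrangian form of Bernoulli's equation; see for instance~\cite{LHC1976}.
We integrate it and use $\Phi(Y(0),0)\geq0$.
\end{proof}

%------------------------------------------------------------------------------
\section{Height of the bubbles}
\label{section:B}
In this section we assume that
\begin{equation}\label{B:U}
U=g\zeta(X), \qquad g>0, \qquad |\zeta(X)-\zeta(X')|\leq|X-X'|,
\end{equation}
and we put $h(t)=\sup_{\Gamma(t)}\zeta$.
The principal case is $\zeta(X)=z$.
On the initial state we assume that, for some $a\geq0$,
\begin{equation}\label{B:init}
0\leq\zeta\leq a \quad\mbox{on}\quad\Gamma(0), \qquad
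\{X\in\overline{D} \,;\, \zeta(X)>a\}\subset\Omega(0),
\end{equation}
and we fix $t_0>0$ such that
\begin{equation}\label{B:t0}
a\leq\frac12gt_0^2, \qquad \kappa\leq\frac{1}{20}g^2t_0^3.
\end{equation}
Replacing $(t,t_0,\Phi)$ by $(\sqrt{g}\,t,\sqrt{g}\,t_0,\Phi/\sqrt{g})$, we may take $g=1$, and we do so in
the lemmas and the proofs of this section.
We begin with a lower bound for the action of a path which stays below a parabola.

\begin{lemma}\label{B:lem1}
Let $f$ be a Lipschitz function on $[0,\tau]$ such that $f(0)=0$ and $f(\sigma)\leq\frac58\sigma^2$.
Then for any $c\in[-1,\frac54]$ we have
\[
\int_0^\tau\Bigl(\frac12f'(\sigma)^2-f(\sigma)\Bigr){\rm d}\sigma\geq c\tau f(\tau)-B(c)\tau^3,
\qquad B(c)=\frac{5}{54}(1+c)^3-\frac{c^3}{6}.
\]
\end{lemma}

\begin{proof}[{\bf Proof}.]
Put $\sigma_1=\frac49(1+c)\tau\in[0,\tau]$ and define a continuous function $q$ by
\[
q(\sigma)=
\begin{cases}
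 \frac54\sigma & \mbox{for}\quad 0\leq\sigma\leq\sigma_1, \\
 \frac94\sigma_1-\sigma & \mbox{for}\quad \sigma_1\leq\sigma\leq\tau.
\end{cases}
\]
Then $q(\tau)=c\tau$.
From $\frac12f'^2\geq qf'-\frac12q^2$ and an integration by parts we get
\[
\int_0^\tau\Bigl(\frac12f'^2-f\Bigr){\rm d}\sigma
\geq c\tau f(\tau)-\int_0^\tau\Bigl(\frac12q^2+(1+q')f\Bigr){\rm d}\sigma.
\]
Since $1+q'=\frac94$ on $(0,\sigma_1)$ and $1+q'=0$ on $(\sigma_1,\tau)$, the last integral is at most
\[
\Bigl(\frac{25}{32}+\frac{45}{32}\Bigr)\frac{\sigma_1^3}{3}
+\frac16\Bigl(\frac{125}{64}\sigma_1^3-c^3\tau^3\Bigr)
=\frac{135}{128}\sigma_1^3-\frac{c^3}{6}\tau^3=B(c)\tau^3. \qedhere
\]
\end{proof}

We will use the three values
\begin{equation}\label{B:values}
B\Bigl(-\frac58\Bigr)=\frac{35}{768}, \qquad B(0)=\frac{5}{54}, \qquad B\Bigl(\frac54\Bigr)=\frac{35}{48}.
\end{equation}
In the next two lemmas we suppose that the desired estimate is known up to some time $t\in[0,T]$, that is,
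\begin{equation}\label{B:boot}
h(s)\leq\frac58(s+t_0)^2 \qquad\mbox{for}\quad 0\leq s\leq t.
\end{equation}

\begin{lemma}\label{B:lem2}
Assume \eqref{B:boot} and put $\tau=t+t_0$.
Then for any $c\in[-1,\frac54]$ we have
\begin{equation}\label{B:lower}
\Phi(\cdot,t)\geq c\tau\zeta-B(c)\tau^3 \qquad\mbox{on}\quad\Gamma(t).
\end{equation}
Moreover,
\begin{equation}\label{B:Harnack}
\tau\partial_t\Phi(\cdot,t)\leq\frac85\Phi(\cdot,t)+\frac{7}{96}\tau^3
\qquad\mbox{in}\quad\overline{\Omega(t)}.
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof}.]
Let $Y$ be a surface trajectory ending at $X\in\Gamma(t)$.
By \eqref{B:init} and \eqref{B:t0} we can write $\zeta(Y(0))=\beta t_0^2$ with $0\leq\beta\leq\frac12$.
Define
\[
f(\sigma)=
\begin{cases}
 \beta\sigma^2 & \mbox{for}\quad 0\leq\sigma\leq t_0, \\
 \zeta(Y(\sigma-t_0)) & \mbox{for}\quad t_0\leq\sigma\leq\tau.
\end{cases}
\]
By \eqref{B:boot}, this function satisfies the hypotheses of Lemma~\ref{B:lem1}.
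We have
\[
\int_0^{t_0}\Bigl(\frac12f'^2-f\Bigr){\rm d}\sigma=\frac13\beta(2\beta-1)t_0^3\leq0,
\]
and $|f'(\sigma)|\leq|\dot{Y}(\sigma-t_0)|$ for almost every $\sigma\in(t_0,\tau)$ by \eqref{B:U}.
Therefore, Lemma~\ref{pre:action} gives $\Phi(X,t)\geq\int_0^\tau(\frac12f'^2-f)\,{\rm d}\sigma$, and
\eqref{B:lower} follows from Lemma~\ref{B:lem1}.

On $\Gamma(t)$, Bernoulli's equation implies $\partial_t\Phi\leq-\zeta$.
On the other hand, \eqref{B:lower} with $c=-\frac58$ reads
\[
-\tau\zeta\leq\frac85\Bigl(\Phi+\frac{35}{768}\tau^3\Bigr)=\frac85\Phi+\frac{7}{96}\tau^3.
\]
Hence the inequality in \eqref{B:Harnack} holds on $\Gamma(t)$.
It extends to $\overline{\Omega(t)}$ by Lemma~\ref{pre:max} applied to $u=\tau\partial_t\Phi-\frac85\Phi$.
\end{proof}

The inequality \eqref{B:Harnack} plays a role similar to that of the differential Harnack inequality of
P. Li and S.-T. Yau~\cite{LiYau1986} for the heat equation.
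By integrating it in time we improve on the assumption \eqref{B:boot}.

\begin{lemma}\label{B:lem3}
If \eqref{B:boot} holds, then
\begin{equation}\label{B:improved}
h(t)\leq\frac58(t+t_0)^2-\frac{t_0^3}{600(t+t_0)}.
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof}.]
The right-hand side of \eqref{B:improved} is increasing in $t$, and at $t=0$ it is larger than
$\frac12t_0^2\geq a$.
It is thus sufficient to estimate $\zeta(X)$ for the points $X\in\Gamma(t)$ with $\zeta(X)>a$.
Such a point belongs to $\Omega(0)$ by \eqref{B:init}, and it does not belong to $\Omega(t)$.
Let $t_1\leq t$ be given by Lemma~\ref{pre:hit}, and put
\[
w(s)=\Phi(X,s)-\frac{5}{96}(s+t_0)^3 \qquad\mbox{for}\quad 0\leq s\leq t_1.
\]
Lemma~\ref{B:lem2} applies at every time $s\leq t$, and \eqref{B:Harnack} yields
\[
(s+t_0)w'(s)\leq\frac85\Phi(X,s)-\frac{8}{96}(s+t_0)^3=\frac85w(s).
\]
Hence $(s+t_0)^{-8/5}w(s)$ is nonincreasing.
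By \eqref{B:t0} we have $w(0)\leq(\frac{1}{20}-\frac{5}{96})t_0^3=-\frac{1}{480}t_0^3$, so that
$w(t_1)\leq-\frac{1}{480}t_0^3$ as well.

Since $X\in\Gamma(t_1)$, we can also use \eqref{B:lower} at time $t_1$ with $c=\frac54$.
With $\tau_1=t_1+t_0$, the two bounds give
\[
\frac54\tau_1\zeta(X)-\frac{35}{48}\tau_1^3\leq\Phi(X,t_1)\leq\frac{5}{96}\tau_1^3-\frac{t_0^3}{480}.
\]
As $\frac45(\frac{35}{48}+\frac{5}{96})=\frac58$, we obtain
$\zeta(X)\leq\frac58\tau_1^2-t_0^3/(600\tau_1)$.
This proves \eqref{B:improved} because $t_1\leq t$.
\end{proof}

These lemmas lead to the principal theorem of the paper, which we state for general $g>0$.

\begin{theorem}\label{B:main}
Let $n\geq1$ and let $(\Omega,\Phi)$ be a classical solution on $[0,T]$ in the case {\rm (H1)} or {\rm (H2)}.
Assume \eqref{B:U} and \eqref{B:init}, and let $t_0>0$ satisfy \eqref{B:t0}.
Then
\begin{equation}\label{B:est}
h(t)<\frac58\,g(t+t_0)^2 \qquad\mbox{for}\quad 0\leq t\leq T,
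\end{equation}
and every point of $\overline{D}$ with $\zeta\geq\frac58g(t+t_0)^2$ belongs to $\Omega(t)$.
Moreover, under the normalization \eqref{pre:kappa} we have
\begin{equation}\label{B:Phi}
\Phi(\cdot,t)\geq-\frac{5}{54}\,g^2(t+t_0)^3 \qquad\mbox{in}\quad\overline{\Omega(t)}.
\end{equation}
\end{theorem}

\begin{proof}[{\bf Proof}.]
We take $g=1$.
Let $V>0$ be an upper bound of $|\nabla\Phi|$.
By (C3) and \eqref{B:U} we have $h(t')\leq h(t)+V(t'-t)$ for $0\leq t\leq t'\leq T$.
Together with Lemma~\ref{B:lem3}, this shows that if \eqref{B:boot} holds up to time $t$, then it holds up to
time $\min\{t+\delta,T\}$, where
\[
\delta=\frac{t_0^3}{600(T+t_0)V}
\]
does not depend on $t$.
As \eqref{B:boot} is true for $t=0$, it is true for $t=T$ after finitely many steps.
Now \eqref{B:est} follows from Lemma~\ref{B:lem3}.

A point with $\zeta\geq\frac58(t+t_0)^2$ lies in $\Omega(0)$ by \eqref{B:init} and on no $\Gamma(s)$ with
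$s\leq t$ by \eqref{B:est}.
It therefore lies in $\Omega(t)$ by Lemma~\ref{pre:hit}.
Finally, \eqref{B:Phi} follows from \eqref{B:lower} with $c=0$ and Lemma~\ref{pre:max} with $u=-\Phi$.
\end{proof}

%------------------------------------------------------------------------------
\section{Energy}
\label{section:E}
Theorem~\ref{B:main} concerns the bubbles only.
In this section we estimate the energy, which controls the spikes too in a mean square sense.

We take $D=\mathbf{R}^{n+1}$ and $U=gz$, and consider a classical solution which is periodic in
$\boldsymbol{x}$.
We regard it as defined on $\mathbf{T}\times\mathbf{R}$, where $\mathbf{T}$ is a flat torus of arbitrary size,
and we denote by $\langle\cdot\rangle$ the mean value over $\mathbf{T}$.
In order to integrate by parts we make the following assumption.
\begin{itemize}
\item[(P)]
$\Gamma(t)$ is a smooth family of compact embedded hypersurfaces, $\Omega(t)$ lies on one side of $\Gamma(t)$,
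and $\Phi$ is of class $C^2$ up to the free surface.
For some $R_0$ we have $\{z>R_0\}\subset\Omega(t)\subset\{z>-R_0\}$ on $[0,T]$.
Initially $\Omega(0)=\{z>\eta_0(\boldsymbol{x})\}$ with $0\leq\eta_0\leq a$.
\end{itemize}
The surface may overturn at later times.
We put
\[
E_{\rm kin}(t)=\frac{1}{2|\mathbf{T}|}\int_{\Omega(t)}|\nabla\Phi|^2\,{\rm d}X, \qquad
M(t)=\frac{1}{|\mathbf{T}|}\int_{\mathbf{T}\times\mathbf{R}}
 z\,(\mathbf{1}_{\{z>0\}}-\mathbf{1}_{\Omega(t)})\,{\rm d}X.
\]
Thus $gM(t)\geq0$ is the released potential energy per unit area, which corresponds to $E_p$ in
\eqref{intro:KMW}.
If $\Gamma(t)$ is a graph $z=\eta(\boldsymbol{x},t)$, then $M=\frac12\langle\eta^2\rangle$.

Since $\Phi$ is bounded, harmonic, and periodic in $\{z>R_0\}$, its Fourier expansion shows that
$\Phi_\infty(t)=\langle\Phi(\cdot,R,t)\rangle$ does not depend on $R>R_0$, and that $\nabla\Phi$ decays
exponentially as $z\to\infty$, uniformly in $t$.
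The next lemma expresses the balance of energy and of vertical momentum.
Identities of this kind are classical; see T. B. Benjamin and P. J. Olver~\cite{BenjaminOlver1982} and
also~\cite{AlazardZuily}.

\begin{lemma}\label{E:lem}
Assume {\rm (P)} and put $\phi_0(\boldsymbol{x})=\Phi(\boldsymbol{x},\eta_0(\boldsymbol{x}),0)$.
Then $E_{\rm kin}-gM$ is constant in time, and
\[
M'(t)=\langle\phi_0\rangle-\Phi_\infty(t)-g\langle\eta_0\rangle t.
\]
\end{lemma}

\begin{proof}[{\bf Proof}.]
For $R>R_0$ let $\Omega_R=\Omega(t)\cap\{z<R\}$.
For any $C^1$ function $f$, the kinematic condition and $\Delta\Phi=0$ give
\[
\frac{\rm d}{{\rm d}t}\int_{\Omega_R}f\,{\rm d}X
=\int_{\Omega_R}(\partial_t+\nabla\Phi\cdot\nabla)f\,{\rm d}X
 -\int_{\{z=R\}}f\,\partial_z\Phi\,{\rm d}\boldsymbol{x}.
\]
The mean value of $\partial_z\Phi$ on $\{z=R\}$ vanishes.
Taking $f=1$ and $f=z$, we find
\[
|\Omega_R|=|\mathbf{T}|\bigl(R-\langle\eta_0\rangle\bigr), \qquad
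M'(t)=-\frac{1}{|\mathbf{T}|}\int_{\Omega_R}\partial_z\Phi\,{\rm d}X.
\]
In particular, $M'(0)=\langle\phi_0\rangle-\Phi_\infty(0)$.

The pressure $P=-\partial_t\Phi-\frac12|\nabla\Phi|^2-gz$ vanishes on $\Gamma(t)$ and satisfies
$(\partial_t+\nabla\Phi\cdot\nabla)\nabla\Phi=-\nabla(P+gz)$.
Taking $f=\partial_z\Phi$, we obtain
\[
M''(t)=\bigl\langle(P+(\partial_z\Phi)^2)|_{z=R}\bigr\rangle+g\bigl(R-\langle\eta_0\rangle\bigr).
\]
As $R\to\infty$ the right-hand side tends to $-\Phi_\infty'(t)-g\langle\eta_0\rangle$, which proves the
formula for $M'$.
Taking $f=\frac12|\nabla\Phi|^2+gz$, we obtain
\[
\frac{\rm d}{{\rm d}t}\int_{\Omega_R}f\,{\rm d}X
=-\int_{\{z=R\}}(P+f)\,\partial_z\Phi\,{\rm d}\boldsymbol{x}
=\int_{\{z=R\}}\partial_t\Phi\,\partial_z\Phi\,{\rm d}\boldsymbol{x}.
\]
The last integral tends to zero uniformly in $t$ as $R\to\infty$, so that $E_{\rm kin}-gM$ is constant.
\end{proof}

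\begin{theorem}\label{E:main}
Assume {\rm (P)} and let $t_0>0$ satisfy \eqref{B:t0}.
Then, whatever the period is, we have for $0\leq t\leq T$
\begin{align*}
M(t)&\leq\frac{5}{216}\,g^2(t+t_0)^4+\kappa t+\frac{a^2}{2}, \\
E_{\rm kin}(t)&\leq\frac{5}{216}\,g^3(t+t_0)^4+g\kappa t+E_{\rm kin}(0).
\end{align*}
\end{theorem}

\begin{remark}
For a graph, the root mean square of $\eta$ is therefore at most $0.22\,gt^2$ as soon as $t/t_0$ exceeds an
absolute constant.
\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{E:main}}.]
Assumption (P) implies (H2) and \eqref{B:init} with $\zeta=z$.
By \eqref{B:Phi} we have $-\Phi_\infty(t)\leq\frac{5}{54}g^2(t+t_0)^3$.
Since $\langle\phi_0\rangle\leq\kappa$ and $\langle\eta_0\rangle\geq0$, Lemma~\ref{E:lem} gives
\[
M'(t)\leq\kappa+\frac{5}{54}g^2(t+t_0)^3.
\]
We integrate this and use $M(0)\leq\frac12a^2$ and $E_{\rm kin}(t)-E_{\rm kin}(0)=g(M(t)-M(0))$.
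\end{proof}

%------------------------------------------------------------------------------
\section{Time-dependent forces}
\label{section:F}
At the price of larger constants, the same argument applies to forces which depend on time and have any
direction, with no assumption on the position of the fluid.
We put $d(X)={\rm dist}(X,\Gamma(0))$ and assume only that
\begin{equation}\label{F:U}
|U(X,t)|\leq\gamma(t)\bigl(a+d(X)\bigr),
\end{equation}
where $a\geq0$ and $\gamma$ is continuous and nonnegative.
For example, \eqref{F:U} holds with $\gamma(t)=|g(t)|$ if $U=g(t)z$ and $|z|\leq a$ on $\Gamma(0)$.

\begin{theorem}\label{F:main}
Let $(\Omega,\Phi)$ be a classical solution on $[0,T]$ in the case {\rm (H1)} or {\rm (H2)}, and assume
\eqref{F:U}.
If $X\in\Omega(0)$ and $X\notin\Omega(t)$, then
\begin{equation}\label{F:est}
d(X)\leq4\sqrt{\kappa t}+5t\int_0^t\gamma(s)\,{\rm d}s+2a.
\end{equation}
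If $U=0$, then $d(X)\leq\sqrt{2\kappa t}$.
\end{theorem}

\begin{remark}
The case $U=0$ is the incompressible Richtmyer--Meshkov problem at $A=1$, in which the bubbles are expected to
advance like $t^\theta$.
The theorem gives $\theta\leq\frac12$, to be compared with the prediction $\theta=0.4$ in~\cite{Alon1995}.
\end{remark}

\begin{remark}
The theorem applies also to water waves of any amplitude in a bounded or periodic basin.
It shows that a point $X$ of the bottom cannot be uncovered before the right-hand side of \eqref{F:est} reaches
$d(X)$.
\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{F:main}}.]
We fix $t$ and put $G=\int_0^t\gamma(s)\,{\rm d}s$ and $m=Ga+G^2t$.
Let $s\leq t$, let $Y$ be a surface trajectory on $[0,s]$, and put
$J=\frac12\int_0^s|\dot{Y}(\sigma)|^2\,{\rm d}\sigma$.
The Cauchy--Schwarz inequality gives $d(Y(\sigma))\leq\sqrt{2tJ}$ for $0\leq\sigma\leq s$, and we have
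\[
G\bigl(a+\sqrt{2tJ}\bigr)\leq\frac12J+m.
\]
Hence Lemma~\ref{pre:action} and \eqref{F:U} yield $\Phi(Y(s),s)\geq\frac12J-m$.
Since every point of $\Gamma(s)$ is the end of such a trajectory, it follows that
\begin{equation}\label{F:two}
d^2\leq4t(\Phi+m), \qquad G\,\partial_t\Phi\leq G|U|\leq\gamma(s)(\Phi+2m)
\qquad\mbox{on}\quad\Gamma(s).
\end{equation}

Let $t_1\leq t$ be the time given by Lemma~\ref{pre:hit}, and suppose first that $G>0$.
By Lemma~\ref{pre:max}, the inequality $G\,\partial_t\Phi\leq\gamma(s)(\Phi+2m)$ holds in
$\overline{\Omega(s)}$.
Integrating it at the point $X$, we get $\Phi(X,t_1)+2m\leq{\rm e}(\kappa+2m)$.
The first inequality in \eqref{F:two} then gives
\[
d(X)^2\leq4{\rm e}\kappa t+4(2{\rm e}-1)mt\leq16\kappa t+18\bigl(tGa+(tG)^2\bigr)
\leq16\kappa t+(5tG+2a)^2,
\]
which implies \eqref{F:est}.

If $G=0$, then $U=0$ on $[0,t]$.
Whenever $U=0$ on $[0,t]$, we have $\partial_t\Phi\leq0$ on $\Gamma(s)$, and hence in $\overline{\Omega(s)}$,
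for $s\leq t$.
For a surface trajectory arriving at $X$ at time $t_1$, Lemma~\ref{pre:action} gives
$J\leq\Phi(X,t_1)\leq\kappa$.
Therefore $d(X)\leq\sqrt{2\kappa t}$.
\end{proof}

%------------------------------------------------------------------------------
\section{Optimality}
\label{section:O}
In this section we show that the powers of $t$ in Theorems~\ref{B:main} and \ref{E:main} cannot be lowered.
We first construct an exact solution which leaves the flat state at $t=-\infty$.
We use conformal variables, as in~\cite{DKSZ1996}, and a fixed point argument in an algebra of Fourier series,
in the spirit of the work of J. Duchon and R. Robert~\cite{DuchonRobert1988} on vortex sheets.

\begin{lemma}\label{O:lem}
Let $n=1$ and $g=1$.
There exist $\varepsilon\in(0,\frac{1}{10}]$ and a smooth solution of \eqref{intro:eq} on $-\infty<t<0$,
$2\pi$-periodic in $x$ and classical on compact time intervals, such that $\Omega(t)=\{z>\eta(x,t)\}$ and
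\[
|\eta|\leq2\varepsilon{\rm e}^t, \qquad \bigl|\Phi|_{z=\eta}\bigr|\leq2\varepsilon{\rm e}^t, \qquad
\min_x\eta(x,t)<0<\max_x\eta(x,t).
\]
\end{lemma}

\begin{proof}[{\bf Proof}.]
We look for a conformal map $w\mapsto w+W(w,t)$ of the upper half-plane onto $\Omega(t)$, with values
$x+{\rm i}z$, and for a holomorphic function $F$ such that $\Phi(w+W,t)={\rm Re}\,F(w,t)$.
On the real axis $w=\xi$ we write
\[
W={\rm i}(1+{\rm sgn}\,D_\xi)y, \qquad F=(1+{\rm sgn}\,D_\xi)\psi, \qquad D_\xi=-{\rm i}\partial_\xi,
\]
with real periodic functions $y={\rm Im}\,W$ and $\psi={\rm Re}\,F$, where ${\rm sgn}\,0=0$.
Then $W$ and $F$ contain only nonnegative frequencies and extend holomorphically to ${\rm Im}\,w>0$.
The velocity is the complex conjugate of $F_w/(1+W_w)$, so that the kinematic condition and Bernoulli's
equation take the form
\begin{equation}\label{O:conf}
\begin{cases}
 y_t+|D_\xi|\psi=-{\rm Im}\bigl(W_t\overline{W_\xi}\bigr), \\[0.5ex]
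 \psi_t+y={\rm Re}\,\dfrac{F_\xi W_t}{1+W_\xi}-\dfrac{|F_\xi|^2}{2|1+W_\xi|^2}.
\end{cases}
\end{equation}

Let $\mathscr{A}$ be the Banach algebra of the series
\[
f=\sum_{j=0}^\infty\sum_{|k|\leq j}f_{jk}{\rm e}^{jt+{\rm i}k\xi} \quad(t\leq0), \qquad
\|f\|=\sum_{j,k}|f_{jk}|<\infty.
\]
It is stable under complex conjugation and under ${\rm sgn}\,D_\xi$.
Let $\mathscr{Y}$ be the subspace of the real-valued series containing only terms with $j\geq2$, and let
$\mathscr{X}=\{f\in\mathscr{Y} \,;\, f_t\in\mathscr{Y}\}$ with the norm $\|f_t\|$.
On the $(j,k)$ coefficients of $(y,\psi)$, the left-hand side of \eqref{O:conf} acts as the matrix
\[
\begin{pmatrix} j & |k| \\ 1 & j \end{pmatrix}.
\]
For $j\geq2$ and $|k|\leq j$ its determinant is at least $j^2/2$, and the entries of its inverse are bounded by
$2/j$.
Hence the left-hand side of \eqref{O:conf} is an isomorphism from $\mathscr{X}^2$ onto $\mathscr{Y}^2$.
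Moreover, it vanishes on $(y,\psi)=({\rm e}^t\cos\xi,-{\rm e}^t\cos\xi)$.

We put $y=\varepsilon{\rm e}^t\cos\xi+\tilde{y}$ and $\psi=-\varepsilon{\rm e}^t\cos\xi+\tilde{\psi}$.
Since $|k|\leq j$, the functions $W_t$, $W_\xi$, and $F_\xi$ are bounded linear functions of
$(\varepsilon,\tilde{y},\tilde{\psi})\in\mathbf{R}\times\mathscr{X}^2$ with values in $\mathscr{A}$, and they
contain only terms with $j\geq1$.
Expanding $(1+W_\xi)^{-1}$ in a Neumann series, we see that the right-hand side of \eqref{O:conf} is an analytic
map from a neighborhood of the origin into $\mathscr{Y}^2$, which vanishes at the origin together with its
derivative.
By the implicit function theorem, for small $\varepsilon$ there is a solution with
$(\tilde{y},\tilde{\psi})=O(\varepsilon^2)$ in $\mathscr{X}^2$.

We fix $\varepsilon\in(0,\frac{1}{10}]$ so small that
$|\tilde{y}|,|\tilde{\psi}|\leq\frac12\varepsilon{\rm e}^t$, and $|W_w|\leq\frac12$ for ${\rm Im}\,w\geq0$.
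For $t<0$ the series converge with all their derivatives, uniformly in ${\rm Im}\,w\geq0$ and locally uniformly
in $t$.
Therefore $w+W$ maps the upper half-plane conformally onto the region above a smooth periodic graph, and $\Phi$
is smooth and bounded together with its derivatives on compact time intervals.
The stated inequalities follow from those for $\tilde{y}$ and $\tilde{\psi}$.
\end{proof}

\begin{theorem}\label{O:main}
There is an absolute constant $c_0>0$ with the following property.
For any $n\geq1$, $g>0$, $t_0>0$, and $T\geq2t_0$, there is a smooth periodic solution of \eqref{intro:eq} on
$[0,T]$ which satisfies {\rm (P)} and \eqref{B:t0}, and for which
\[
h(T)\geq\frac{c_0\,gT^2}{\log^2(T/t_0)}, \qquad M(T)\geq\frac{c_0\,g^2T^4}{\log^4(T/t_0)}.
\]
\end{theorem}

\begin{proof}[{\bf Proof}.]
It suffices to treat $n=1$, since a plane flow is also a flow in higher dimensions.
Put $S=3\log(T/t_0)>2$ and $\ell=gT^2/S^2$.
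We restrict the solution of Lemma~\ref{O:lem} to $[-S-1,-1]$, move the origin of time to $-S-1$, and multiply
lengths by $\ell$, times by $\sqrt{\ell/g}$, and the potential by $\sqrt{g\ell^3}$.
This gives a solution of \eqref{intro:eq} on $[0,T]$.
We then translate it upward by $z_0>0$ so that the minimum of the initial surface is zero, and subtract
$gz_0t$ from the potential so that Bernoulli's equation is preserved.
Since ${\rm e}^{-S}=(t_0/T)^3$, assumption (P) holds with
\[
a=4\varepsilon\ell{\rm e}^{-S}\leq\varepsilon gt_0^2, \qquad\mbox{and}\qquad
\kappa\leq4\varepsilon\sqrt{g\ell^3}\,{\rm e}^{-S}\leq\frac{\varepsilon}{2}g^2t_0^3.
\]
Thus \eqref{B:t0} is satisfied.
Let $\eta_*=\eta(\cdot,-1)$ be the profile given by Lemma~\ref{O:lem} at time $-1$.
It is a fixed nonconstant function with a positive maximum, and we have
\[
h(T)\geq\ell\max\eta_*, \qquad
M(T)\geq\frac{\ell^2}{2}\bigl\langle(\eta_*-\langle\eta_*\rangle)^2\bigr\rangle.
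\]
This proves the theorem.
\end{proof}

For a uniform gravity we do not know whether the logarithms can be removed from Theorem~\ref{O:main}.
For the class of forces \eqref{B:U}, a spherical cavity of the type studied by
Lord Rayleigh~\cite{Rayleigh1917} shows that the order $gt^2$ is attained without any loss, and that the
constant $\frac58$ is not far from the best one which is valid in all dimensions.

\begin{theorem}\label{O:radial}
Let $n\geq2$.
In the estimate \eqref{B:est} of Theorem~\ref{B:main}, the constant $\frac58$ cannot be replaced by a number
smaller than $\alpha_n=\frac{n-1}{2(n+2)}$.
In particular, the best constant independent of $n$ for the forces \eqref{B:U} lies between $\frac12$ and
$\frac58$.
\end{theorem}

\begin{proof}[{\bf Proof}.]
We take $g=1$, $D=\mathbf{R}^{n+1}$, and $\zeta(X)=\max\{0,\min\{|X|,2-|X|\}\}$.
For $0<a<1$ we look for a solution of the form
\[
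\Omega(t)=\{r(t)<|X|<R(t)\}, \qquad \Phi=b(t)-\frac{Q(t)}{n-1}|X|^{1-n}, \qquad Q=r^n\dot{r}=R^n\dot{R},
\]
which starts from rest with $r(0)=a$ and $R(0)=2$.
Then \eqref{B:init} holds, $\kappa=0$, and we can take $t_0=\sqrt{2a}$.
Bernoulli's equation on the outer sphere determines $b$.
As long as $r\leq1$ and $R\geq2$, the equation on the inner sphere becomes
\[
\frac{\dot{Q}}{n-1}\bigl(r^{1-n}-R^{1-n}\bigr)-\frac{Q^2}{2}\bigl(r^{-2n}-R^{-2n}\bigr)=r.
\]
Since $R^{n+1}-r^{n+1}$ is constant, this is a regular second order equation for $r$ with $\ddot{r}(0)>0$.
Multiplying it by $Q$ and integrating, we find
\[
r^{2n}\dot{r}^2\bigl(r^{1-n}-R^{1-n}\bigr)=4\alpha_n\bigl(r^{n+2}-a^{n+2}\bigr).
\]
Hence $r$ and $R$ increase, $\dot{r}$ remains bounded while $r\leq1$, and $\dot{r}^2\geq4\alpha_n(r-a)$.
Consequently $r$ reaches the value $1$ at a time $T\leq\alpha_n^{-1/2}$, and $h(T)=1$.
If \eqref{B:est} holds with a constant $\alpha$ in place of $\frac58$, then
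$1<\alpha(\alpha_n^{-1/2}+\sqrt{2a})^2$.
Letting $a\to0$, we obtain $\alpha\geq\alpha_n$.
\end{proof}

%------------------------------------------------------------------------------
\end{document}
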